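\documentclass{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\rk}{rk}
\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\F{\mathbb F}\def\T{\mathbb T}\def\I{\mathbb I}
\def\cO{\mathcal O}\def\cP{\mathcal P}\def\cH{\mathcal H}\def\cI{\mathcal I}
\def\ga{\mathfrak a}\def\gm{\mathfrak m}\def\gp{\mathfrak p}\def\gh{\mathfrak h}
\def\eps{\varepsilon}
\newcommand{\smallmat}[4]{\bigl(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\bigr)}

\begin{document}

\title{The non-vanishing of Darmon cycles}
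\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a real quadratic field, $p\geq5$ a prime inert in $K$, and $\psi$ a ring class character of $K$ of any order and of conductor prime to $p$. Darmon cycles are the higher weight analogues of Darmon points. We prove that the $p$-adic Abel--Jacobi image of the Darmon cycle attached to $\psi$ is non-zero for all newforms of level $p$ and weight $k$, apart from a number of exceptions that is bounded independently of $k$. For odd $\psi$, we also prove that the $p$-adic analytic function of the weight whose derivative computes the Darmon point on an elliptic curve of conductor $p$ is never identically zero.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a newform of weight $2$ whose level is exactly divisible by a prime $p$, and let $K$ be a real quadratic field in which $p$ is inert. Darmon \cite{Dar} used $p$-adic integration to attach to these data local points on the abelian variety of $f$. He conjectured that they behave like Heegner points over the ring class fields of $K$. Rotger and Seveso \cite{RS} extended the construction to higher weight, where it produces the \emph{Darmon cycles}.

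For a genus character of $K$, these objects can be compared with Heegner points and Heegner cycles; see \cite{BD}, \cite{Mok}, \cite{LMH}, \cite{Se}. This comparison is what allows Darmon--Tornar\'\i a \cite{DT} and Longo--Nicole \cite{LN} to find global points in the derivatives of the Fourier coefficients of the $\Lambda$-adic Shintani and Saito--Kurokawa liftings, and to decide when these points vanish. For a general character $\psi$ there is no Gross--Zagier formula. The results of \cite{DR} and \cite{BSV} on Selmer groups take the non-vanishing of a Darmon point as a hypothesis.

In this paper we prove that, for every $\psi$, Darmon cycles are almost always non-zero. To state the result we need some notation. Let $D>0$ be a non-square discriminant, put $K=\Q(\sqrt D)$, and let $p\geq 5$ be a prime with $\left(\frac Dp\right)=-1$. We fix embeddings of $\bar\Q$ in $\mathbb C$ and in every $\bar\Q_\ell$. For a primitive form $Q=ax^2+bxy+cy^2$ of discriminant $D$, put
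\[
\tau_Q:=\frac{-b+\sqrt D}{2a},\qquad
\gamma_Q:=\begin{pmatrix}(t-bu)/2&-cu\\ au&(t+bu)/2\end{pmatrix},
\]
where $(t,u)$ is the least positive solution of $t^2-Du^2=4$.

An \emph{RM divisor} of discriminant $D$ is a linear combination $z=\sum c_Q[Q]$ of $\SL_2(\Z)$-classes of such forms, with $c_Q\in\bar\Q$. It has \emph{sign} $\eps\in\{\pm1\}$ if the involution $\iota:(a,b,c)\mapsto(-a,b,-c)$ multiplies it by $\eps$. We call $z$ \emph{admissible} if it has a sign and the Dirichlet series
\[
\zeta(z,s):=\sum_Q c_Q\sum_{v\in\Z^2/\pm\gamma_Q^\Z,\ Q(v)>0}Q(v)^{-s}
\]
is not identically zero. There are two basic examples.
\begin{itemize}
\item For a character $\psi$ of the narrow class group of discriminant $D$, the divisor $z_\psi:=\sum\psi(Q)[Q]$ is admissible, because the first coefficient of $\zeta(z_\psi,s)$ is $1$. Its sign is the parity of $\psi$.
\item For a single form $Q$, the divisor $[Q]+[\iota Q]$ is admissible of sign $+1$.
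\end{itemize}

For a newform $f\in S_k(\Gamma_0(p))$, let
\[
J_f^\eps(z)\in K_p\otimes_{\Q_p}\bar\Q_p
\]
be the $p$-adic Abel--Jacobi image of the Darmon cycle attached to $z$, $f$ and the sign $\eps$ at infinity. The definition is recalled in \S\ref{sec4.1}. For $k=2$ it is the logarithm of a Darmon point. Our main result is the following.

\begin{thm}\label{main}
Let $z$ be an admissible RM divisor of sign $\eps$. There is a constant $C=C(p,z)$ such that, for every even $k$, at most $C$ newforms $f\in S_k(\Gamma_0(p))$ satisfy
\[
J_f^\eps(z)=0.
\]
\end{thm}

For comparison, the number of newforms of weight $k$ is $(p-1)k/12+O(1)$.

Our second result concerns individual Hida families. For an eigenform $f\in S_k(\SL_2(\Z))$, let $P_z(f)$ be the Shintani cycle integral of $f$ along $z$; see \eqref{period}. By \cite{Wa}, the condition $P_{z_\psi}(f)\neq0$ implies $L(f/K,\psi,k/2)\neq0$.

\begin{thm}\label{main2}
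Let $z$ be an admissible RM divisor of sign $\eps$. Consider the $p$-ordinary normalized eigenforms $f\in S_k(\SL_2(\Z))$, as $k$ runs over all weights with $(-1)^{k/2}=\eps$. Only finitely many of them satisfy $P_z(f)=0$.
\end{thm}

For $z=z_\psi$ and in this sign, this is the analogue for the twists $L(f/K,\psi,s)$ of Greenberg's conjecture on generic non-vanishing in Hida families. Let $E/\Q$ have conductor $p$. Bertolini and Darmon \cite{BD} interpolate the numbers $P_{z_\psi}(f)$, for $k\equiv2\bmod 2(p-1)$, along the Hida family of $E$. The derivative of the resulting function at $k=2$ is the logarithm of a Frobenius eigencomponent of the Darmon point. Theorem \ref{main2} shows that this function is not identically zero, for any such $E$ and any odd $\psi$. When $\psi$ is a genus character, Kohnen's formula \cite{Ko} expresses it through the Fourier coefficients studied in \cite{DT} and \cite{LN}.

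The proof is organized as follows. In Section \ref{sec2} we show that the eigenforms lying on a closed subset of the spectrum of the big Hecke algebra at $p$ have a density, with denominator dividing $p^2-1$. Section \ref{sec3} contains the main argument. A multiplicity one statement shows that the vanishing of classical cycle integrals and of Darmon's $p$-adic integrals is governed by one and the same closed subset. The classical integrals do not depend on $p$, so the density of this subset is the same for all inert primes, and its denominator must be very small. A computation with Eisenstein series then forces the density to be zero. In Section \ref{sec4} we deduce the two theorems.

Several ingredients have precedents. Torsion Iwasawa modules were used to count automorphic forms by Calegari--Emerton \cite{CE}, and we rely on the sharp bound of Fu \cite{Fu}. The integrality of ranks is used as in the work of Farkas--Linnell \cite{FL} on the Atiyah conjecture. Proposition \ref{local} is an automorphic counterpart of the local sign decomposition of \cite{BKNO}, and its supersingular case is close to Morra's results \cite{Mor}. The link between Darmon's integrals and completed cohomology goes back to Breuil \cite{Br2}.

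We do not prove the rationality conjectures of \cite{Dar} and \cite{RS}. We treat only tame level one. The constant $C$ is not made effective, so Theorem \ref{main} gives no information in a single fixed weight such as $k=2$.

\section{The big Hecke algebra}\label{sec2}

In this section $p\geq5$ is any prime and $\eps$ is a fixed sign. Let $L/\Q_p$ be a finite extension, with integers $\cO$, uniformizer $\varpi$ and residue field $\F$. We enlarge $L$ when necessary. Put
\[
G=\PGL_2(\Q_p),\qquad U=\PGL_2(\Z_p),\qquad\Gamma=\PGL_2(\Z),\qquad\widetilde\Gamma=\PGL_2(\Z[1/p]).
\]
Let $U_j\subset U$ be the principal congruence subgroups and $I$ the pro-$p$ Iwahori subgroup. The group $I$ is torsion-free, of index $p^2-1$ in $U$. We regard $\eps$ as the character of $\PGL_2(\Q)$ which is trivial on matrices of positive determinant and equal to $\eps$ on the others.

Throughout we write $k=n+2$ and $n=2m$. Let $V_n$ be the space of binary forms of degree $n$, with the action $(gP)(v)=\det(g)^mP(g^{-1}v)$. The space $H^1(\Gamma,V_n^\vee\otimes\eps)$ is a direct sum of distinct Hecke eigenlines. There is one line for each eigenform $f\in S_k(\SL_2(\Z))$. It is spanned by a class $\varphi_f$ defined over $\bar\Q$, on which $T_\ell$ acts by $\ell^{-m}a_\ell(f)$. The only other line is spanned by the Eisenstein class, which occurs when $k\geq4$ and $(-1)^{k/2}=\eps$. For any RM divisor $z$ put
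\begin{equation}\label{period}
P_z(f):=\sum_Qc_Q\langle\varphi_f(\gamma_Q),Q^m\rangle\in\bar\Q.
\end{equation}

For a compact $\cO$-module $A$, write $A^*=\Hom_{\rm cont}(A,L)$. Define
\[
M:=H_1(\Gamma,\cO[\![U]\!]\otimes\eps),\qquad
\Pi:=M^*=H^1(\Gamma,\mathcal C(U,L)\otimes\eps)=H^1(\widetilde\Gamma,\mathcal C(G,L)\otimes\eps),
\]
where $\mathcal C$ denotes continuous functions and the last equality is Shapiro's lemma. The group $G$ acts by right translation. The Banach representation $\Pi$ is the part of completed cohomology of tame level one with trivial central character and sign $\eps$.

The group $\Gamma$ has a free subgroup of index $12$. Hence $M$ is a submodule of a finite free $\cO[\![U]\!]$-module. By \cite{Em}, the locally algebraic vectors of $\Pi$ are given by classical cohomology. In particular
\begin{equation}\label{classical}
\Hom_U(\sigma,\Pi)=H^1(\Gamma,\sigma^\vee\otimes\eps)
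\end{equation}
for each finite-dimensional locally algebraic representation $\sigma$ of $U$.

Let $\T\subset\End_G(M)$ be the closed $\cO$-algebra generated by the $T_\ell$ with $\ell\neq p$, and put $X=\Spec\T[1/p]$. The ring $\T$ is a finite product of complete noetherian local rings. It carries a two-dimensional pseudocharacter, unramified outside $p$ and with cyclotomic determinant, whose value on Frobenius at $\ell$ is $T_\ell$. For a closed point $x\in X$ we write $\rho_x$ for the associated Galois representation and $\Pi[x]$ for the eigenspace. An eigenform $f$ gives a point $x_f$.

We use the following form of local-global compatibility.

\begin{thm}[Pa\v sk\=unas, Pan]\label{lgc}
Let $\gm$ be a maximal ideal of $\T$.
\begin{enumerate}
\item The Pontryagin dual of $M/\gm M$ has finite length as a representation of $G$. Its constituents lie in the block attached to the restriction of $\bar\rho_\gm$ to a decomposition group at $p$.
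\item If $\rho_x$ is absolutely irreducible on a decomposition group at $p$, then $\Pi[x]$ is a finite direct sum of copies of an absolutely irreducible non-ordinary unitary Banach representation.
\end{enumerate}
\end{thm}

See \cite[\S6.3]{Pan}. It is shown there that $M_\gm$ belongs to the stated block, and that the centre of the block acts through $\T$. The assertions then follow from the description of the blocks in \cite{Pa}.

We now turn to counting. For a finitely generated $\cO[\![U]\!]$-module $A$, put
\begin{equation}\label{rank}
\rk A:=\frac{\operatorname{rank}_{\cO[\![I]\!]}A}{p^2-1}.
\end{equation}
For a character $\kappa$ of $\Z_p^\times$, let $C_\kappa$ be the space of continuous functions $h$ on the primitive vectors of $\Z_p^2$ with $h(uv)=\kappa(u)^2h(v)$. The group $U$ acts by $(gh)(v)=\kappa(\det g)h(g^{-1}v)$. If $\kappa$ has conductor $p^j$ with $j\geq2$, then $\sigma_\kappa:=C_\kappa^{U_j}$ is irreducible of dimension $(p+1)p^{j-1}$, and it determines $\kappa$ up to inversion.

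\begin{thm}[Fu, Harris]\label{fu}
If $\rk A=0$, then
\[
\dim\Hom_{U_1}(V_n,A^*)=O(1)\qquad\text{and}\qquad\dim(A^*)^{U_j}=O(p^{2j}),
\]
with constants depending only on $A$.
\end{thm}

The first estimate is the main algebraic theorem of \cite{Fu}, for a single copy of $\SL_2$. The second is in \cite{Ha}.

\begin{cor}\label{mult}
Let $A$ be a finitely generated $\cO[\![U]\!]$-module.
\begin{enumerate}
\item $\dim\Hom_U(V_n,A^*)=n\rk A+O(1)$.
\item If $\rk A=0$, then $\dim\Hom_U(\sigma_\kappa,A^*\otimes_L\bar\Q_p)$ is bounded independently of $\kappa$.
\end{enumerate}
\end{cor}

\begin{proof}
Since $U$ has no non-trivial finite normal subgroup, $\cO[\![U]\!]$ is a prime ring \cite{AB}. Its ring of fractions $\mathcal Q$ is therefore simple artinian. So for suitable integers $a,b$ with $a/b=\rk A$, there are maps in both directions between $A^b$ and $\cO[\![U]\!]^a$ whose cokernels have rank zero. Part (1) is clear for free modules, and Theorem \ref{fu} transfers it to $A$.

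For (2), note that $\sigma_\kappa$ has $\gg p^j$ non-isomorphic conjugates over $L$. Each has dimension at least $p^j$, and all occur in $(A^*)^{U_j}$ with the same multiplicity. Now apply Theorem \ref{fu}.
\end{proof}

The $\mathcal Q$-module $W:=\mathcal Q\otimes M$ has finite length and contains $M$. Fitting's lemma gives a decomposition
\[
W=\bigoplus_{\gp\in\cP}W_\gp,\qquad W_\gp\neq0,
\]
where $\cP\subset X$ is a finite set of primes of $\T$. The ideal $\gp$ acts nilpotently on $W_\gp$, and elements outside $\gp$ act invertibly. Since $\T$ acts faithfully on $M$, the closed sets $V(\gp)$ with $\gp\in\cP$ cover $X$. For a closed subset $Z\subset X$, with radical ideal $\ga\subset\T$, define
\[
r(Z):=\rk(M/\ga^jM)\quad(j\gg0).
\]
Thus $r(Z)$ is a sum of positive contributions, one for each $\gp\in\cP\cap Z$.

\begin{prop}\label{count}
The number of normalized eigenforms $f\in S_k(\SL_2(\Z))$ with $x_f\in Z$ is $r(Z)k+O(1)$. Moreover $(p^2-1)\,r(Z)\in\Z$ and $r(X)=1/12$.
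\end{prop}

\begin{proof}
Apply Corollary \ref{mult}(1) to $M/\ga^jM$ and use \eqref{classical}. The other two assertions follow from \eqref{rank} and the dimension formula for $S_k(\SL_2(\Z))$.
\end{proof}

Suppose now that $p\equiv1\bmod4$. Let $\chi$ be the Legendre symbol, extended to $\Q_p^\times$ by $\chi(p)=1$. Then $\chi\circ\det$ is trivial on $\widetilde\Gamma$, so multiplication by it defines an involution $\theta$ of $\Pi$ and of $M$. We have
\[
\theta g=\chi(\det g)g\theta\quad(g\in G),\qquad \theta T_\ell=\chi(\ell)T_\ell\theta.
\]
Hence $\theta$ acts on $X$ and permutes $\cP$.

\begin{prop}\label{even}
If $p\equiv1\bmod 4$ and $\theta Z=Z$, then the integer $(p^2-1)\,r(Z)$ is even.
\end{prop}

\begin{proof}
The module $M/\ga^jM$ is the sum of the two eigenspaces of $\theta$, and both are stable under $I$. If $u$ is a non-square unit, then $\smallmat u001$ normalizes $I$ and interchanges them. So they have the same rank.
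\end{proof}

\section{The vanishing locus of a period}\label{sec3}

In this section $p\geq5$ is any prime with $\left(\frac Dp\right)=-1$. We assume that $L$ contains $K_p$ and the coefficients of the RM divisors under consideration.

Let $S\subset U$ be the stabilizer in $G$ of $\tau_0:=\sqrt D$. Then $S=\mu\times S_1$, with $\mu$ cyclic of order $p+1$ and $S_1\simeq\Z_p$. The element $w=\smallmat{-1}001$ normalizes $S$ and acts on it by inversion. For a representation $B$ of $G$ and a sign $\delta$, let $B^{S,\delta}$ be the $\delta$-eigenspace of $w$ on $B^S$.

\subsection{Multiplicity one}

For a smooth character $\xi:\Q_p^\times\to\bar\F_p^\times$, write $\pi_\xi$ for the parabolic induction of $\xi\otimes\xi^{-1}$.

\begin{prop}\label{local}
\leavevmode
\begin{enumerate}
\item The space $\pi_\xi^S$ is a line on which $w$ acts by $\xi(-1)$, and $H^1(S,\pi_\xi)=0$.
\item If $\pi$ is supersingular, then $\dim\pi^{S,\delta}=1$ for both signs $\delta$.
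\item If $B$ is an admissible, absolutely irreducible, non-ordinary unitary Banach representation of $G$, then $\dim B^{S,\delta}\leq1$ for both signs $\delta$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (1) holds because $S$ acts simply transitively on $\mathbb P^1(\Q_p)$.

For (2), by \cite{BL} and \cite{Br1} there is an exact sequence
\[
0\longrightarrow R\xrightarrow{\ T\ }R\longrightarrow\pi\longrightarrow0,\qquad R=\text{c-}\Ind_U^G\sigma,
\]
where $\sigma$ is a twist of $\operatorname{Sym}^e\bar\F_p^2$ and $e\leq p-1$ is even. The isomorphism of \cite{Br1} exchanging $e$ and $p-1-e$ allows us to assume $e>0$.

View $R$ as a space of sections on the vertices of the Bruhat--Tits tree. An edge determines a unipotent subgroup of $\PGL_2(\F_p)$ at each of its ends. The component of $T$ along the edge projects to the line of coinvariants at one end, and maps this isomorphically to the line of invariants at the other end.

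Write $R=\bigoplus_{j\geq0}R_j$ according to the distance from the vertex fixed by $S$. The group $S$ is transitive on each sphere. For $j\geq1$, let $S_j\simeq\Z_p$ be the stabilizer of a vertex at distance $j$, which we choose to be fixed by $w$. It acts on $\sigma$ through the unipotent group $N$ of the inward edge. By Shapiro's lemma,
\[
H^0(S,R_j)=\sigma^N,\qquad H^1(S,R_j)=\sigma_N\otimes\Hom(S_j,\F_p).
\]
Both are lines. As $e$ is even, $w$ has the same sign on $\sigma^N$ and $\sigma_N$. It therefore has opposite signs on $H^0$ and $H^1$. Since $e>0$, the map $\sigma^N\to\sigma_N$ is zero. So the inward part of $T$ is zero on $H^0$, and the outward part is zero on $H^1$.

The outward part $R_j\to R_{j+1}$ is injective. Hence the cokernel of $T$ on $H^0(S,R)$ is a line, on which $w$ has the same sign as on $H^0(S,R_1)$. The inward part $R_{j+1}\to R_j$ is surjective, because any $p$ of the invariant lines span $\sigma$. It remains surjective on $H^1$, since $S$ has cohomological dimension one. Hence the kernel of $T$ on $H^1(S,R)$ is a line, on which $w$ has the same sign as on $H^1(S,R_1)$. The space $\pi^S$ is an extension of these two lines, and (2) follows.

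For (3), it suffices to find an invariant lattice whose reduction $\bar B$ satisfies $\dim\bar B^{S,\delta}\leq1$. By \cite{Pa}, either $\bar B$ is supersingular, or it has the same semisimplification as $\pi_\xi\oplus\pi_{\xi'}$, where $\xi(-1)=-\xi'(-1)$. Parts (1) and (2) settle the matter unless one of these, say $\pi_\xi$, is reducible.

In that case the constituents are a character, a twisted Steinberg representation and $\pi_{\xi'}$. Since $B$ is irreducible, we may choose the lattice so that the socle of $\bar B$ is the character: take the dual lattice to be the image of a projective envelope, as in \cite[\S4]{Pa}. By \cite[\S10.1]{Pa}, there are no non-split extensions between the other two constituents, and $\pi_\xi$ is the only non-split extension of the Steinberg representation by the character. So $\bar B$ is an extension of $\pi_{\xi'}$ by $\pi_\xi$, and (1) applies again.
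\end{proof}

From now on we take
\[
\delta:=-\eps,\qquad \mathcal N:=(M_S)^{w=\delta}[1/p].
\]
Thus $\mathcal N$ is the continuous dual of $\Pi^{S,\delta}$. Its fibre at a closed point $x$ is dual to $\Pi[x]^{S,\delta}$.

\begin{cor}\label{fg}
The module $\mathcal N$ is finitely generated over $\T[1/p]$. If $f\in S_k(\SL_2(\Z))$ is an eigenform which is not ordinary at $p$, then the fibre of $\mathcal N$ at $x_f$ has dimension at most one. If $p\equiv1\bmod4$, the same holds at $\theta x_f$.
\end{cor}

\begin{proof}
By Proposition \ref{local}, every irreducible smooth mod $p$ representation has finite-dimensional $S$-invariants. Theorem \ref{lgc}(1) and the topological Nakayama lemma give the first assertion.

If $f$ is not ordinary, then $\rho_{x_f}$ is absolutely irreducible at $p$. By \eqref{classical}, $V_n$ occurs exactly once in $\Pi[x_f]$. So $\Pi[x_f]$ is irreducible and non-ordinary, by Theorem \ref{lgc}(2). The same is then true of its twist $\Pi[\theta x_f]$. Now use Proposition \ref{local}(3).
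\end{proof}

The next statement is well known. We include a proof adapted to our definition of $\cP$.

\begin{prop}\label{dim}
For $\gp\in\cP$, the ring $\T/\gp$ has Krull dimension at least $3$.
\end{prop}

\begin{proof}
Suppose not. Then there is an element $b$ of the maximal ideal of $\T/\gp$ such that $\T/(\gp,\varpi,b)$ is finite. The module $A=M/(\gp,\varpi)M$ has positive rank over $\Omega=\F[\![U_1]\!]$.

By Theorem \ref{lgc}(1) and Proposition \ref{local}, $A/bA$ is finitely generated over $\F[\![S_1]\!]$. Its $U_j$-coinvariants thus have dimension $O(p^j)$. This means that $A/bA$ has canonical dimension at most one \cite[\S2]{EP}, so $\Ext^i_\Omega(A/bA,\Omega)=0$ for $i\leq1$. The kernel of $b$ on $A$ has rank zero, because the cokernel does. Hence $b$ is bijective on the non-zero module $\Hom_\Omega(A,\Omega)$. This is impossible, since $b$ is topologically nilpotent on $A$.
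\end{proof}

\subsection{The closed set attached to an RM divisor}

Let $\gh:=U\tau_0\simeq U/S$. This is the set of integers of $K_p$ whose reduction is not in $\F_p$. Right translation by $w$ acts on $\gh$ by $\tau\mapsto\bar\tau$. Put
\[
\cH:=H^1(\Gamma,\mathcal C(\gh,L)\otimes\eps).
\]
Let $z$ be an RM divisor whose discriminant is prime to $p$ and belongs to the field $K$. It defines a linear form on $\cH$ by
\[
z(\Phi):=\sum_Qc_Q\,\Phi(\gamma_Q)(\tau_Q).
\]
A topological generator $t$ of $S_1$ gives an exact sequence
\[
0\longrightarrow\mathcal C(U/S,\cO)\longrightarrow\mathcal C(U/\mu,\cO)\xrightarrow{\ t-1\ }\mathcal C(U/\mu,\cO)\longrightarrow0.
\]
So $\cH\to\Pi^S$ is surjective, and its kernel is a quotient of $H^0(\Gamma,\mathcal C(U/\mu,L)\otimes\eps)$. The latter consists of constant functions, so it is killed by $\eta:=T_2-3$. Therefore $z\circ\eta$ descends to a bounded form on $\Pi^S$ and defines an element $\tilde z\in\mathcal N$. Note that $\eta$ does not vanish at any cusp form, nor at any Eisenstein series of weight $k\geq4$.

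Define the closed subset
\[
Z(z):=\operatorname{Supp}\bigl(\mathcal N/\T[1/p]\,\tilde z\bigr)\subset X.
\]
Let $\Phi\in\cH$ be an eigenclass whose image in $\Pi[x]^{S,\delta}$ is non-zero. Nakayama's lemma gives
\begin{equation}\label{closed}
z(\Phi)=0\quad\Longrightarrow\quad x\in Z(z).
\end{equation}
The converse holds if $\eta(x)\neq0$ and the fibre of $\mathcal N$ at $x$ is a line.

For $\tau\in\gh$ put
\[
Q_\tau:=\frac{(x-\tau y)(x-\bar\tau y)}{\tau-\bar\tau}\in V_2.
\]
Then $gQ_\tau=Q_{g\tau}$, $Q_{\bar\tau}=-Q_\tau$ and $Q_{\tau_Q}=Q/\sqrt D$.

\begin{prop}\label{locus}
Let $z$ have discriminant $D$. Let $f\in S_k(\SL_2(\Z))$ be an eigenform which is not ordinary at $p$, with $(-1)^{k/2}=\eps$.
\begin{enumerate}
\item $P_z(f)=0$ if and only if $x_f\in Z(z)$.
\item If $p\equiv1\bmod4$, there is an RM divisor $z'$ of discriminant $Dp^2$, independent of $f$ and $k$, such that $P_{z'}(f)=0$ if and only if $\theta x_f\in Z(z)$.
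\end{enumerate}
\end{prop}

\begin{proof}
Put $\Phi(\gamma)(\tau)=\langle\varphi_f(\gamma),Q_\tau^m\rangle$. The image of $\Phi$ in $\Pi$ is the image of $Q_{\tau_0}^m$ under the injection $V_n\to\Pi$ given by \eqref{classical}. So it is non-zero, and $w$ acts on it by $(-1)^m=\delta$. Since $z(\Phi)=D^{-m/2}P_z(f)$, part (1) follows from Corollary \ref{fg}.

For (2), regard $\varphi=\varphi_f$ as a $U$-fixed vector in the smooth representation
\[
\pi_n=\varinjlim_jH^1(\widetilde\Gamma,\mathcal C(G/U_j,L)\otimes V_n^\vee\otimes\eps).
\]
Recall that $\pi_n\otimes V_n$ embeds in $\Pi$. With $g=\smallmat p001$, set
\[
u:=\sum_{h\in\mu}\chi(\det h)\,hg\varphi.
\]
The vector $u$ is fixed by $w$, and $S$ acts on it by $\chi\circ\det$.

We check that $u\neq0$. The vertices $hgU$ are the $p+1$ neighbours of the base vertex. The function $\chi\circ\det$ on them has sum zero, so it lies in the irreducible Steinberg representation of $\PGL_2(\F_p)$. If $u$ were zero, all the vectors $hg\varphi$ would therefore be equal. Their sum is $T_p\varphi$, so $\varphi$ would span a character of $G$. Then $p^{-m}a_p(f)=\pm(p+1)$, which is false for a cusp form.

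Consequently $\theta(u\otimes Q_{\tau_0}^m)$ is a non-zero vector in $\Pi[\theta x_f]^{S,\delta}$. Choose a cocycle $\tilde\varphi$ on $\widetilde\Gamma$, with values in $\mathcal C(G/U,L)\otimes V_n^\vee\otimes\eps$, which represents $\varphi$. Our vector is the image of the eigenclass $\Phi'\in\cH$ given by
\[
\Phi'(\gamma)(y\tau_0)=\sum_{h\in\mu}\chi(\det yh)\,\langle\tilde\varphi(\gamma)(yhg),Q_{y\tau_0}^m\rangle\qquad(y\in U).
\]

To evaluate $z(\Phi')$, we may replace $\gamma_Q$ by $\gamma_Q^{p+1}$ and divide by $p+1$. This power fixes every neighbour of the base vertex. Write such a neighbour as $\beta U$, with $\beta$ an integral matrix of determinant $p$. Conjugation by $\beta$ gives
\[
\langle\tilde\varphi(\gamma_Q^{p+1})(\beta),Q^m\rangle=\langle\varphi(\beta^{-1}\gamma_Q^{p+1}\beta),(\beta^{-1}Q)^m\rangle.
\]
Here $Q':=p\cdot\beta^{-1}Q$ is a primitive form of discriminant $Dp^2$, and $\beta^{-1}\gamma_Q^{p+1}\beta$ is a power of $\gamma_{Q'}$. So $z(\Phi')=(p\sqrt D)^{-m}P_{z'}(f)$, for an RM divisor $z'$ depending only on $z$ and $p$. We conclude by Corollary \ref{fg}.
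\end{proof}

\subsection{The density of the vanishing locus}

From now on $z$ is admissible, of discriminant $D$ and sign $\eps$.

\begin{prop}\label{eis}
Suppose that $p\geq13$ and $p\equiv1\bmod4$. Then
\[
r\bigl(Z(z)\cup\theta Z(z)\bigr)<1/12.
\]
\end{prop}

\begin{proof}
We must find $\gp\in\cP$ such that neither $\gp$ nor $\theta\gp$ lies in $Z(z)$. Choose $m_0\in\{1,2\}$ with $(-1)^{m_0}=\delta$. For positive $m\equiv m_0\bmod (p-1)/2$, the Eisenstein class of weight $k=2m+2$ has sign $\eps$. It defines a point
\[
x_m\in X,\qquad T_\ell\mapsto\ell^{-m}+\ell^{m+1}.
\]
These $m$ fall into two classes modulo $p-1$. On each class, the $x_m$ are specializations of a homomorphism $\T\to\cO[\![1+p\Z_p]\!]$, so their closure is irreducible. The involution $\theta$ interchanges the two resulting curves. Choose $\gp\in\cP$ such that $V(\gp)$ contains one of them; then $V(\theta\gp)$ contains the other. It is thus enough to show that $\gp\notin Z(z)$ whenever $\gp\in\cP$ and $V(\gp)$ contains one of the two curves. Take $x=x_m$ on that curve, with $m$ large.

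\emph{Step 1: $\tilde z$ is non-zero in the fibre at $x$.} Let $E_k$ be the Eisenstein series of weight $k$. Hecke's unfolding gives
\[
\int_{\tau}^{\gamma_Q\tau}E_k(u)Q(u,1)^m\,du=C_{k,D}\sum_{0\neq v\in\Z^2/\pm\gamma_Q^\Z}Q(v)^{-k/2},\qquad C_{k,D}\neq0,
\]
where $\tau$ is in the complex upper half-plane. The form $\iota Q$ represents the same integers as $-Q$, and $z$ has sign $(-1)^{k/2}$. So the period of $E_k$ along $z$ is $2C_{k,D}\,\zeta(z,k/2)$. A non-zero Dirichlet series does not vanish at large real arguments. The claim follows as in Proposition \ref{locus}(1).

\emph{Step 2: the local ring $\T_x$ is regular.} For all but finitely many odd $j$, the space $H^1(\Z[1/p],\Q_p(j))$ is one-dimensional \cite{Sch}. So we may assume that both $\Ext^1$ groups between the two characters in $\rho_x$ are lines. By \cite[\S1.5]{BC}, the reducibility ideal of the pseudocharacter over $\T_x/\gm_x^2$ is then principal. Modulo this ideal, the pseudocharacter is determined by one character of $\Z_p^\times$, since the determinant is fixed. Hence $\T_x$ has embedding dimension at most $2$.

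By Proposition \ref{dim}, we have $\dim\T_x/\gp'\T_x\geq2$ for each $\gp'\in\cP$ with $x\in V(\gp')$. So $\T_x$ is regular of dimension $2$, the prime $\gp$ is the only such $\gp'$, and $\T_\gp$ is a field.

\emph{Step 3: $\tilde z$ is non-zero in $\mathcal N_\gp$.} Suppose that $b\tilde z=0$ with $b\notin\gp$. Let $\gm$ be the maximal ideal of $\T$ containing $\gp$. After multiplying $\tilde z$ and $b$ by powers of $p$, we may view this as a relation in $(M_\gm)_S$.

The ratio of the two characters in $\bar\rho_\gm$ is the third or fifth power of the mod $p$ cyclotomic character. As $p\geq13$, the corresponding block consists of two irreducible principal series. Theorem \ref{lgc}(1) and Proposition \ref{local}(1) then give
\[
H_1(S,M_\gm/bM_\gm)=0.
\]
Hence the kernel of $b$ on $(M_\gm)_S$ is the image of the kernel of $b$ on $M_\gm$. The latter kernel lies in $\bigoplus_{\gp'\neq\gp}W_{\gp'}$. By Step 2, this sum is killed by an element of $\T$ which does not vanish at $x$. That contradicts Step 1.

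Finally, the number of ordinary eigenforms of weight $k$ is bounded \cite{Hi1}. By Proposition \ref{count}, $V(\gp)$ therefore contains a point $x_f$ with $f$ non-ordinary. By Corollary \ref{fg} and semicontinuity, $\mathcal N_\gp$ has dimension at most one over the field $\T_\gp$. So it is generated by $\tilde z$, which means that $\gp\notin Z(z)$.
\end{proof}

We now let the prime vary, and write $r_\ell$, $Z_\ell$ for the objects attached to $\ell$.

\begin{thm}\label{key}
For every prime $p\geq5$ with $\left(\frac Dp\right)=-1$, we have $r_p(Z_p(z))=0$. Equivalently, if $\ga\subset\T$ is the ideal of $Z_p(z)$, then $\rk(M/\ga M)=0$.
\end{thm}

\begin{proof}
Choose a prime $q\geq13$, different from $p$, with $q\equiv5\bmod8$ and $\left(\frac Dq\right)=-1$. Such primes exist: if $K=\Q(\sqrt2)$ then all primes congruent to $5$ modulo $8$ are inert, and otherwise $K$ is linearly disjoint from $\Q(\zeta_8)$. Let $z'$ be the divisor given by Proposition \ref{locus}(2) at $q$.

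For $(-1)^{k/2}=\eps$, let $\nu(k)$ be the number of normalized eigenforms $f\in S_k(\SL_2(\Z))$ with
\[
P_z(f)\,P_{z'}(f)=0.
\]
Ordinary forms contribute only $O(1)$. So Propositions \ref{locus} and \ref{count}, applied at $q$, give
\[
\nu(k)=dk+O(1),\qquad d:=r_q\bigl(Z_q(z)\cup\theta Z_q(z)\bigr).
\]

Now let $\ell\geq5$ be any other prime with $\left(\frac D\ell\right)=-1$. Apply Proposition \ref{locus}(1) at $\ell$ to both $z$ and $z'$. This gives
\begin{equation}\label{compare}
d=r_\ell\bigl(Z_\ell(z)\cup Z_\ell(z')\bigr).
\end{equation}
Hence the denominator $e$ of $d$ divides $\ell^2-1$ for all but finitely many inert primes $\ell$. By Dirichlet's theorem, these primes fill the non-trivial coset of a subgroup of index two in $(\Z/eD\Z)^\times$. They therefore generate this group. So $(\Z/e\Z)^\times$ has exponent at most two, and $e\mid24$.

By Proposition \ref{even}, $e$ also divides $(q^2-1)/2$, which is not divisible by $8$. Thus $12d\in\Z$. But $0\leq d<1/12$ by Proposition \ref{eis}, so $d=0$. Taking $\ell=p$ in \eqref{compare} finishes the proof.
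\end{proof}

\section{Darmon cycles and Hida families}\label{sec4}

In this section we prove Theorems \ref{main} and \ref{main2}. We keep the ideal $\ga$ of Theorem \ref{key}.

\subsection{Darmon cycles}\label{sec4.1}

We first recall the construction. It is due to Darmon \cite{Dar} in weight $2$. In higher weight it rests on Orton's $\mathcal L$-invariant \cite{Or}; see \cite{RS} and \cite{Se}. We identify $P\in V_n$ with the polynomial $P(t,1)$.

Let $f\in S_k(\Gamma_0(p))$ be a newform. Its modular symbol of sign $\eps$ gives distributions $\mu_f\{a,b\}$, for $a,b\in\mathbb P^1(\Q)$, which are not all zero. They act on locally analytic functions on $\Q_p$ with a pole of order at most $n$ at infinity, and they kill $V_n$. The Cauchy transform
\[
F(\tau)=\int\frac{d\mu_f\{a,b\}(t)}{\tau-t}
\]
is rigid analytic on the $p$-adic upper half-plane and determines $\mu_f\{a,b\}$.

Let $\log$ be the branch of the logarithm determined by the $\mathcal L$-invariant of $f$. There is a unique \emph{indefinite integral}
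\[
\cI(\tau;a,b;P)\in K_p\otimes_{\Q_p}\bar\Q_p\qquad(\tau\in K_p\setminus\Q_p,\ P\in V_n(K_p))
\]
which is linear in $P$, additive in the path $\{a,b\}$, invariant under $\SL_2(\Z[1/p])$, and satisfies
\begin{equation}\label{diff}
\cI(\tau_2;a,b;P)-\cI(\tau_1;a,b;P)=\int\log\Bigl(\frac{t-\tau_2}{t-\tau_1}\Bigr)P(t)\,d\mu_f\{a,b\}(t).
\end{equation}
By uniqueness, $\cI$ transforms under $\Gamma$ by $\eps$, has the Hecke eigenvalues of $f$ away from $p$, and commutes with conjugation on $K_p$. Up to a non-zero normalizing factor, the Abel--Jacobi image of the Darmon cycle is
\[
J_f^\eps(z)=\sum_Qc_Q\,\cI(\tau_Q;a,\gamma_Qa;Q_{\tau_Q}^m).
\]
It does not depend on the cusp $a$.

Project $\cI$ to $\bar\Q_p$ by the multiplication map, and put, for $\tau\in\gh$,
\[
\Psi\{a,b\}(\tau):=\cI(\tau;a,b;Q_\tau^m)+\delta\,\cI(\bar\tau;a,b;Q_{\bar\tau}^m).
\]
This is a modular symbol for $\Gamma$ with values in $\mathcal C(\gh,L)\otimes\eps$. The cocycle $\gamma\mapsto\Psi\{\infty,\gamma\infty\}$ defines an eigenclass $\Phi_f\in\cH$. Since $\cI$ commutes with conjugation,
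\begin{equation}\label{JPhi}
J_f^\eps(z)=0\quad\Longrightarrow\quad z(\Phi_f)=0.
\end{equation}

\begin{prop}\label{nonzero}
The image of $\Phi_f$ in $\Pi[x_f]^{S,\delta}$ is non-zero.
\end{prop}

\begin{proof}
We first show that $\Psi\neq0$. Fix $a,b$ with $\mu_f\{a,b\}\neq0$, and put $G_i(\tau)=\cI(\tau;a,b;(t-\tau)^i)$ for $0\leq i\leq n$. These functions are given by power series near each point of $\gh$. Since $\mu_f\{a,b\}$ kills $V_n$, equation \eqref{diff} gives
\[
G_0'=F,\qquad G_i'=-iG_{i-1}\quad(i\geq1).
\]
We have $Q_\tau=(t-\tau)+(t-\tau)^2/(\tau-\bar\tau)$. If $\Psi\{a,b\}=0$, it follows that
\[
\sum_{j=0}^m\binom mjG_{m+j}(\tau)(\tau-\tau')^{m-j}
=-\delta\sum_{j=0}^m\binom mj(-1)^jG_{m+j}(\tau')(\tau-\tau')^{m-j}
\]
for $\tau'=\bar\tau$. A convergent power series in two variables which vanishes at all pairs $(\tau,\bar\tau)$ is zero. So the identity holds for independent $\tau,\tau'$ near $\tau_0,\bar\tau_0$.

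Differentiate $m$ times in $\tau'$. The left side becomes $\pm m!\,G_m(\tau)$, while the right side remains a polynomial in $\tau$ of degree at most $m$. So $F=\pm G_m^{(m+1)}/m!$ vanishes near $\tau_0$, and hence everywhere. This contradicts $\mu_f\{a,b\}\neq0$.

Suppose now that $\Phi_f$ maps to zero in $\Pi$. Then $\Psi$, viewed as a symbol with values in $\mathcal C(U,L)$, is a boundary symbol. It thus comes from a continuous function on $U$ which is left invariant under $\smallmat1{\Z_p}01$. On such functions $T_\ell$ acts as $\ell d_\ell+d_\ell^{-1}$, where $d_\ell$ is left translation by $\smallmat\ell001^{\pm1}$. Since $\Psi\neq0$, it follows that $a_\ell(f)\to2$ as $\ell\to1$ in $\Z_p$. By Chebotarev's theorem, the Galois representation of $f$ then has trace $2$ on the absolute Galois group of $\Q(\mu_{p^\infty})$. This contradicts its absolute irreducibility.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
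If $J_f^\eps(z)=0$, then $x_f\in Z(z)$ by \eqref{JPhi}, Proposition \ref{nonzero} and \eqref{closed}. The classical cohomology class of $f$ then gives a non-zero element of
\[
\Hom_{U_1}\bigl(V_n,(M/\ga M)^*\bigr)\otimes_L\bar\Q_p.
\]
Distinct newforms have distinct eigenvalues away from $p$, so they give linearly independent elements. By Theorems \ref{key} and \ref{fu}, the dimension of this space is bounded independently of $n$.
\end{proof}

\subsection{Hida families}

A Hida family has boundedly many members in each weight, so Theorem \ref{key} does not by itself prevent the family from lying in $Z(z)$. We get around this by using the Galois conjugates of its members of weight $2$. We need the following result from \cite{Hi2}.

\begin{thm}[Hida]\label{hida}
Let $g$ run over an infinite set of weight $2$ specializations of a cuspidal Hida family without complex multiplication. Then the degree of $a_p(g)$ over $\Q(\mu_{p^\infty})$ is unbounded.
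\end{thm}

A family of tame level one has no complex multiplication. Indeed, the CM field would have to be split at $p$ and unramified at every other prime.

\begin{proof}[Proof of Theorem \ref{main2}]
Suppose that infinitely many of the forms in question satisfy $P_z(f)=0$. After passing to a subset, we may assume that they lie on one Hida family, with coefficient ring a domain $\I$, and that $m$ is fixed modulo $p-1$. Let $\boldsymbol\kappa:\Z_p^\times\to\I^\times$ be the square root of the weight character which specializes to $u\mapsto u^m$ at these forms. Then $\boldsymbol\kappa(-1)=\delta$.

By the construction of Greenberg--Stevens \cite{GS}, twisted by $\boldsymbol\kappa\circ\det$, the family has an eigenclass
\[
\boldsymbol\varphi\in H^1(\Gamma,C_{\boldsymbol\kappa}^\vee\otimes\eps)
\]
whose classical specialization is non-zero at all but finitely many arithmetic points. For $\tau\in\gh$, the form $\sqrt D\,Q_\tau$ takes values in $\Z_p^\times$ on primitive vectors. So we may define $h_\tau:=\boldsymbol\kappa\circ(\sqrt D\,Q_\tau)\in C_{\boldsymbol\kappa}$. It satisfies $gh_\tau=h_{g\tau}$ and $h_{\bar\tau}=\delta h_\tau$. Put
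\[
\mathcal L(z):=\sum_Qc_Q\langle\boldsymbol\varphi(\gamma_Q),\boldsymbol\kappa\circ Q\rangle\in\I.
\]
At each of our forms $f$, this element specializes to a multiple of $P_z(f)$. It therefore has infinitely many zeros, and so $\mathcal L(z)=0$.

Now specialize at a point where $\boldsymbol\kappa$ becomes a character $\kappa$ of finite order and large conductor. Such a point corresponds to a newform $g$ of weight $2$. We obtain a non-zero eigenclass $\varphi\in H^1(\Gamma,\sigma_\kappa^\vee\otimes\eps)$. By multiplicity one, we may scale it to be defined over $\bar\Q$. It satisfies
\begin{equation}\label{wt2}
\sum_Qc_Q\langle\varphi(\gamma_Q),\kappa\circ Q\rangle=0.
\end{equation}

Let $F_\infty$ be the field generated by $\mu_{p^\infty}$, $\mu_{p-1}$ and the $c_Q$. It is a finite extension of $\Q(\mu_{p^\infty})$. Every conjugate $\varphi'$ of $\varphi$ over $F_\infty$ is a non-zero eigenclass in the same space, and it also satisfies \eqref{wt2}. By \eqref{classical} and the irreducibility of $\sigma_\kappa$, it defines an injection $\sigma_\kappa\to\Pi[x']$, where $x'$ is its system of eigenvalues. Hence the class
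\[
\gamma\longmapsto\bigl(\tau\mapsto\langle\varphi'(\gamma),h_\tau\rangle\bigr)
\]
has non-zero image in $\Pi[x']^{S,\delta}$, and it is killed by $z$. By \eqref{closed}, we get $x'\in Z(z)$.

The number of conjugates of $g$ over $F_\infty$ is therefore at most
\[
\dim\Hom_U\bigl(\sigma_\kappa,(M/\ga M)^*\otimes_L\bar\Q_p\bigr).
\]
By Theorem \ref{key} and Corollary \ref{mult}(2), this is bounded independently of $g$. That contradicts Theorem \ref{hida}.
\end{proof}

\begin{rmk}
The sign condition in Theorem \ref{main2} cannot be dropped. Let $\psi$ be a genus character of parity $\eps$, and suppose $(-1)^{k/2}=-\eps$. Then $L(f/K,\psi,s)$ is a product of two $L$-functions with root number $-1$, so $P_{z_\psi}(f)=0$ for every $f$. Theorem \ref{main} needs no such condition, because Darmon's integral gives a non-zero vector of sign $\delta$ in every even weight.
\end{rmk}

\end{document}
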